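\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\db}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{Uniformization of the large $N$ Harish-Chandra--Itzykson--Zuber integral}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We evaluate the large $N$ limit $I(\mu,\nu)$ of the Harish-Chandra--Itzykson--Zuber integral for arbitrary compactly supported spectral measures $\mu$ and $\nu$. We prove that both measures can be parametrized by Cauchy transforms in a common variable, and that $I(\mu,\nu)$ is an explicit average over cross-ratios in this variable. For bounded densities, the same parametrization solves Matytsin's boundary value problem. If the densities are piecewise constant and one of them has no gaps, $I(\mu,\nu)$ is a finite sum of trilogarithms and elementary terms, evaluated at the solution of a finite system of logarithmic equations.
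\end{abstract}

\section{Introduction}

We study the Harish-Chandra--Itzykson--Zuber (HCIZ) integral \cite{HC,IZ}
\begin{equation}\label{HCIZ}
\mathcal I_N=\int_{U(N)}e^{N\Tr(D_NUE_NU^*)}dU
=\frac{\det\left(e^{Nd_ie_j}\right)_{i,j=1}^N}{\Delta(d)\Delta(e)}\prod_{j=1}^{N-1}\frac{j!}{N^j},
\end{equation}
where $dU$ is the Haar probability measure, $D_N,E_N$ are Hermitian matrices with eigenvalues $d_i,e_j$, and $\Delta$ is the Vandermonde determinant. This integral governs the two-matrix model, non-intersecting Brownian bridges, and the asymptotics of Schur polynomials. Suppose that $D_N$ and $E_N$ have uniformly bounded norms and that their empirical spectral measures converge to $\mu$ and $\nu$. Guionnet and Zeitouni \cite{GZ} proved that the limit
\begin{equation}
I(\mu,\nu)=\lim_{N\to\infty}N^{-2}\log\mathcal I_N
\end{equation}
exists and depends only on $\mu$ and $\nu$. Write $\Sigma(\mu)=\iint\log|x-y|d\mu(x)d\mu(y)$. If $\mu$ and $\nu$ have bounded densities $\rho_\mu$ and $\rho_\nu$, then, as predicted by Matytsin \cite{Matytsin} and proved in \cite{GZ,Guionnet} (see also \cite{BGH}),
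\begin{align}
&I(\mu,\nu)=\frac12\int x^2d(\mu+\nu)-\frac{\Sigma(\mu)+\Sigma(\nu)}2-\frac34-\inf S(\rho,w),\label{Mat}\\
&S(\rho,w)=\int_0^1\!\!\int_\R\Big(\frac12\rho w^2+\frac{\pi^2}6\rho^3\Big)dx\,dt.
\end{align}
The infimum is over probability densities $\rho(\cdot,t)$ and velocity fields $w$ such that
\begin{equation}\label{weak}
\int_0^1\!\!\int_\R\rho\,(\phi_t+w\phi_x)\,dx\,dt=\int\phi(x,1)d\nu(x)-\int\phi(x,0)d\mu(x)
\end{equation}
for all bounded $C^1$ functions $\phi$ with bounded gradient. These are the only results on the HCIZ integral which we use.

\medskip

Formula (\ref{Mat}) leaves a free boundary problem to be solved. The function $f=w+i\pi\rho$ should satisfy the complex Burgers equation $f_t+ff_x=0$, while only its imaginary part is prescribed at $t=0$ and $t=1$. Matytsin found particular solutions but no general one, and the problem has remained a well-known obstacle, see \cite{GM,BBMP,GNT}. Explicit answers are known in special situations, for example if one spectrum is equispaced, if both measures are semicircular \cite{BBMP}, or if one is the free convolution of the other with a semicircle law \cite{MKMZ}. There are also expansions at weak coupling \cite{ZJ,GGN}, and free energy formulas for the polynomial two-matrix model in terms of a given spectral curve \cite{Bertola}. For atomic measures, the associated Brownian bridges have been analyzed with two starting and two ending points \cite{DKV}, and with several such points at low temperature \cite{DK}. To our knowledge, no evaluation is available for general $\mu$ and $\nu$ at arbitrary coupling.

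\medskip

We obtain one by adapting the method which Claeys and Romano \cite{CR}, building on \cite{CW}, used for equilibrium problems with the two-particle interaction $\Delta(\lambda)\Delta(\lambda^\theta)$. They pull back two Cauchy transforms, defined on different domains and coupled along a cut, to a single plane, in which a Cauchy integral solves the problem. In Matytsin's problem, the functions $x+f(x,0)$ and $y-f(y,1)$ also live in two different planes, and we will pull them back to a common one. The additional difficulty is that the uniformizing maps now depend on $\mu$ and $\nu$ and have to be found.

The result is simplest for step densities,
\begin{equation}\label{steps}
\rho_\mu=\sum_{k=0}^p\gamma_k1_{(x_k,\infty)},\qquad \rho_\nu=\sum_{l=0}^q\delta_l1_{(y_l,\infty)},
\end{equation}
with $x_0<\dots<x_p$, $y_0<\dots<y_q$, and non-zero jumps $\gamma_k,\delta_l$. Since these are probability densities, $\sum\gamma_k=\sum\delta_l=0$ and $\sum\gamma_kx_k=\sum\delta_ly_l=-1$. We write $m(\mu)=\int x\,d\mu$, $\Li_3$ for the trilogarithm, and
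\begin{equation}\label{kappa}
\kappa(s_1,s_2,r_1,r_2)=\frac{(s_1+r_1)(s_2+r_2)}{(s_1+r_2)(s_2+r_1)}
=1-\frac{(s_1-s_2)(r_1-r_2)}{(s_1+r_2)(s_2+r_1)}.
\end{equation}

\begin{theorem}\label{thm:steps}
Let $\mu,\nu$ be given by (\ref{steps}). Assume that no gap in the support of $\mu$ has the same mass to its left as a gap in the support of $\nu$; this holds in particular if one of the supports is an interval. Then the equations
\begin{equation}\label{Bethe}
x_k=a+\sum_{l=0}^q\delta_l\log(\xi_k+\eta_l),\qquad y_l=b+\sum_{k=0}^p\gamma_k\log(\xi_k+\eta_l)
\end{equation}
have a solution with $a,b\in\R$, $0<\xi_0<\dots<\xi_p$, and $0<\eta_0<\dots<\eta_q$. The points $-\xi_k,\eta_l$ are unique up to a common M\"obius transformation, and
\begin{multline}\label{Li3}
I(\mu,\nu)=m(\mu)m(\nu)+\frac{ab}2-\frac14\sum_{k,l}\gamma_k\delta_l\big(x_ky_l+\log(\xi_k+\eta_l)\big)^2\\
-\frac14\sum_{k,k',l,l'}\gamma_k\gamma_{k'}\delta_l\delta_{l'}\Re\Li_3\big(\kappa(\xi_k,\xi_{k'},\eta_l,\eta_{l'})\big)-\frac{\Sigma(\mu)+\Sigma(\nu)}2-\frac34.
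\end{multline}
\end{theorem}

\begin{remark}
The terms $\Sigma(\mu)=-\frac12\sum\gamma_k\gamma_{k'}(x_k-x_{k'})^2(\log|x_k-x_{k'}|-\frac32)$ and $\Sigma(\nu)$ are elementary. Step densities without gaps are dense, and $I$ is continuous. Indeed, the bound $|\Tr((D-D')UEU^*)|\leq\|E\|\Tr|D-D'|$ gives
\begin{equation}\label{Lip}
|I(\mu,\nu)-I(\mu',\nu')|\leq R\big(W_1(\mu,\mu')+W_1(\nu,\nu')\big)
\end{equation}
for measures on $[-R,R]$, where $W_1$ is the Wasserstein distance.
\end{remark}

We now turn to general measures. We write $|\sigma|$ for the total mass of a measure $\sigma$, and $\HH$ for the upper half plane. By a {\em pair} we mean two functions
\begin{equation}\label{pair}
A(u)=a_0+\int\frac{u}{u-r}d\tau(r),\qquad B(u)=b_0+\int\frac{u}{u+s}d\sigma(s),
\end{equation}
where $a_0,b_0\in\R$ and $\sigma,\tau$ are non-zero finite positive measures on $(0,\infty)$. To a pair we attach two increasing functions on $(0,\infty)$ and a measure on $(0,\infty)^2$,
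\begin{equation}
X(s)=A(-s),\qquad Y(r)=B(r),\qquad d\Pi(s,r)=\frac{sr}{(s+r)^2}d\sigma(s)d\tau(r).
\end{equation}
If $|\Pi|=1$, we say that the pair {\em represents} $(\mu,\nu)$ when $X(s)$ has law $\mu$ and $Y(r)$ has law $\nu$ under $\Pi$. For absolutely continuous measures this amounts to $|\Pi|=1$ together with
\begin{equation}\label{fixed}
d\sigma(s)=\rho_\mu(X(s))\frac{ds}s,\qquad d\tau(r)=\rho_\nu(Y(r))\frac{dr}r.
\end{equation}
In other words, $A$ and $B$ solve a nonlinear Riemann-Hilbert problem, with jumps $B_+-B_-=2\pi i\rho_\mu(A)$ on $(-\infty,0)$ and $A_+-A_-=-2\pi i\rho_\nu(B)$ on $(0,\infty)$.

One pair does not always suffice, because the Brownian bridges may split into groups which never meet. A {\em chain} is a finite or countable, totally ordered family of pairs $(A^i,B^i)$ such that
\begin{itemize}
\item[(a)] for $i<j$, the range of $X^i$ lies to the left of the range of $X^j$, and the range of $Y^i$ lies to the left of the range of $Y^j$,
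\item[(b)] all these ranges are contained in a bounded interval, and $\sum_i|\Pi^i|=1$.
\end{itemize}
We sample $(i,s,r)$ from the disjoint union of the measures $\Pi^i$. The chain represents $(\mu,\nu)$ if these are the laws of $X^i(s)$ and $Y^i(r)$. For two independent samples, with values $(X_1,Y_1)$ and $(X_2,Y_2)$, we define $\kappa$ by (\ref{kappa}) if they come from the same pair, and we set $\kappa=0$ otherwise. Finally we let
\begin{equation}
\Theta=\frac{1-\kappa}{(X_1-X_2)(Y_1-Y_2)}>0,
\end{equation}
extended by continuity to the case where, within one pair, $s_1=s_2$ or $r_1=r_2$.

\begin{theorem}\label{thm:formula}
For any chain which represents $(\mu,\nu)$,
\begin{equation}\label{main}
I(\mu,\nu)=\E\Big[X_1Y_1+\frac34(\kappa-1)+\frac12\log\Theta\Big].
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:exist}
Any two compactly supported probability measures $\mu,\nu$ are represented by a chain. This chain consists of a single pair, unless there are $x_*,y_*\in\R$ with
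\begin{equation}\label{split}
0<\mu((-\infty,x_*))=\nu((-\infty,y_*))<1,\qquad \int\frac{d\mu(x)}{|x-x_*|}+\int\frac{d\nu(y)}{|y-y_*|}<\infty.
\end{equation}
\end{theorem}

The same functions describe the minimizer in (\ref{Mat}). For a pair, we write $J=B-A$.

\begin{theorem}\label{thm:flow}
Let $\mu,\nu$ have bounded densities and be represented by a chain. For $x\in\R$ and $0<t<1$, there is at most one $(i,u)$ with $u\in\HH$ and
\begin{equation}\label{char}
(1-t)A^i(u)+tB^i(u)=x.
\end{equation}
Set $w+i\pi\rho=J^i(u)$ at $(x,t)$ if it exists, and $\rho=w=0$ otherwise. Then $(\rho,w)$ attains the infimum in (\ref{Mat}). Moreover, two pairs which both represent $(\mu,\nu)$ differ by a M\"obius transformation of $u$.
\end{theorem}

\begin{remark}
Like the Schwarz-Christoffel formula, our formulas contain parameters which must be determined, from the finite system (\ref{Bethe}) or from the one-dimensional equations (\ref{fixed}). We do not claim that these can be eliminated. By \cite{GZ}, the integral over the orthogonal group with exponent $\frac N2\Tr(D_NOE_NO^t)$ has the limit $I(\mu,\nu)/2$, so that our results apply to it as well.
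\end{remark}

\begin{remark}
Conformal parametrizations of the liquid region are familiar from dimer models \cite{KO,KP}, and the relation between the two boundary values of $f$ goes back to \cite{Matytsin,GM}. The fixed point argument in Lemma \ref{lem:J} is borrowed from free probability \cite{BB}, and Lemma \ref{lem:compact} is an instance of concentration-compactness \cite{Lions}.
\end{remark}

\subsubsection*{Outline}
Section \ref{sec:pairs} contains continuity, compactness, and approximation results for pairs. In Section \ref{sec:Mat}, we solve Matytsin's problem for a dense class of pairs and deduce Theorems \ref{thm:formula} and \ref{thm:flow}. Theorem \ref{thm:exist} is proved in Section \ref{sec:exist}. In Section \ref{sec:steps}, we prove Theorem \ref{thm:steps} and discuss examples.

\section{General properties of pairs and chains}\label{sec:pairs}

\subsection{Estimates}
We write
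\[\dot X(s)=sX'(s)=\int\frac{sr}{(s+r)^2}d\tau(r),\qquad \dot Y(r)=rY'(r).\]
The marginals of $\Pi$ are $\dot Xd\sigma$ and $\dot Yd\tau$, which explains (\ref{fixed}). The ranges of $X$ and $Y$ are open intervals of lengths $|\tau|$ and $|\sigma|$. Comparing integrands, we find
\begin{equation}\label{dot}
\Big|s\frac{d}{ds}\log\dot X(s)\Big|\leq1,\qquad \dot X(s)\leq\min\{X(s)-X(0),\,X(\infty)-X(s)\},
\end{equation}
and similarly for $Y$.

\begin{lemma}\label{lem:L2}
If $|\Pi|=1$ and $|\sigma|,|\tau|\leq C$, then $\E\kappa^2=1$, and $\E(\log\Theta)^2$ is bounded by a constant which depends only on $C$.
\end{lemma}
\begin{proof}
The measure $\kappa^2\,\Pi\otimes\Pi$ is obtained from $\Pi\otimes\Pi$ by exchanging $r_1$ and $r_2$, which gives the first claim. By (\ref{kappa}),
\begin{equation}\label{Theta}
\frac1\Theta=\omega_X\omega_Y\frac{(s_1+r_2)(s_2+r_1)}{(s_1+s_2)(r_1+r_2)},
\end{equation}
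where
\[\omega_X=\frac{s_1+s_2}{s_1-s_2}\big(X(s_1)-X(s_2)\big)=\int\frac{r(s_1+s_2)}{(s_1+r)(s_2+r)}d\tau(r),\]
and $\omega_Y$ is defined analogously. We have $\dot X(s_1)\leq\omega_X\leq C$ and $\Pi(\dot X\leq\epsilon)\leq C\epsilon$, so $\log\omega_X$ has exponential tails, and so does $\log\omega_Y$. The logarithm of the last factor in (\ref{Theta}) is at most $2|\log(s_2/r_2)|$ in absolute value, and $\Pi(|\log(s/r)|>T)\leq C^2e^{-T}$.
\end{proof}

\subsection{Limits of pairs}
We call a sequence of pairs {\em bounded} if $|\Pi^{(n)}|=1$ and if $a_0,b_0,|\sigma|,|\tau|$ are bounded in $n$. Such a sequence {\em converges} to a chain if there are scales $c_n^i>0$, with $c_n^j/c_n^i\to\infty$ for $i<j$, such that
\begin{equation}\label{conv}
A^{(n)}(c_n^iu)\to A^i(u),\qquad B^{(n)}(c_n^iu)\to B^i(u),
\end{equation}
locally uniformly in $\mathbb C\setminus[0,\infty)$ and $\mathbb C\setminus(-\infty,0]$ respectively. By Helly's theorem and uniqueness of the representation (\ref{pair}), the measures $\sigma^{(n)},\tau^{(n)}$, rescaled by $c_n^i$, then converge vaguely on $(0,\infty)$ to $\sigma^i,\tau^i$. We refer to the intervals $[c_n^i/T,c_n^iT]$ as {\em windows}.

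\begin{lemma}\label{lem:cont}
If a bounded sequence of pairs converges to a chain, then the represented measures converge weakly, and the right hand side of (\ref{main}) converges.
\end{lemma}
\begin{proof}
Let $\epsilon>0$. Since $\sum|\Pi^i|=1$, we can choose $T$ and finitely many indices such that, for large $n$, with $\Pi^{(n)}$-probability at least $1-\epsilon$ both $s$ and $r$ lie in the same one of the corresponding windows. For a generic choice of $T$, the rescaled restriction of $\Pi^{(n)}$ to the square of the $i$-th window converges weakly to the restriction of $\Pi^i$. Together with (\ref{conv}), this proves the first claim.

If two samples lie in the same window, the integrand in (\ref{main}) converges uniformly, by (\ref{conv}) and (\ref{Theta}). If they lie in different windows, then $\kappa\to0$, and $X_1-X_2$, $Y_1-Y_2$ converge uniformly to non-zero limits, so the integrand again converges uniformly. By Lemma \ref{lem:L2}, the integrands are bounded in $L^2$, and hence the limiting integrand is in $L^2$ too. The remaining samples therefore contribute $O(\sqrt\epsilon)$.
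\end{proof}

\begin{lemma}\label{lem:compact}
Every bounded sequence of pairs has a subsequence which converges to a chain.
\end{lemma}
\begin{proof}
For each $n$ and each $\epsilon\in\{1,\frac12,\frac13,\dots\}$, choose a maximal family of disjoint intervals $[c,ec]$ with $(\sigma^{(n)}+\tau^{(n)})$-mass larger than $\epsilon$. There are $O(1/\epsilon)$ of them. Along a diagonal subsequence, their left endpoints form countably many sequences, and the ratio of any two of these converges in $[0,\infty]$. We keep one sequence $c_n^i$ from each class of sequences with finite non-zero limiting ratios, and we order the classes by size. By Helly's theorem on $[0,\infty]$, we may also assume that (\ref{conv}) holds, with limits of the form (\ref{pair}) in which $\sigma^i$ or $\tau^i$ is possibly zero.

Fix $\epsilon$. By maximality, there are finitely many windows such that, for large $n$, the part of $\sigma^{(n)}+\tau^{(n)}$ outside them gives mass at most $\epsilon$ to every interval $[c,ec]$. Since $sr/(s+r)^2\leq e^{-|\log(s/r)|}$, the $\Pi^{(n)}$-probability that $s$ or $r$ lies outside these windows is $O(\epsilon)$. The probability that they lie in different windows tends to $0$. Hence $\sum|\Pi^i|\geq1-O(\epsilon)$, while $\sum|\Pi^i|\leq1$ by vague convergence. We discard the indices with $\Pi^i=0$. The ranges of the remaining pairs are ordered because $X^{(n)}$ and $Y^{(n)}$ are increasing.
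\end{proof}

For $0<\theta<1$, we have the Stieltjes representation
\[\frac{u^\theta}{u^\theta+1}=\int\frac{u}{u+s}d\chi_\theta(s),\qquad d\chi_\theta(s)=\frac{\sin\pi\theta}{\pi(s^\theta+2\cos\pi\theta+s^{-\theta})}\frac{ds}s,\]
where $\chi_\theta$ is a probability measure which tends to the point mass at $1$ as $\theta\to1$. We call a pair {\em regular} if $|\Pi|=1$, $a_0=b_0$, and $\sigma,\tau$ are the multiplicative convolutions of $\chi_\theta$ with compactly supported measures $\sigma_0,\tau_0$ on $(0,\infty)$ of equal mass. In this case
\begin{equation}\label{regular}
A(u)=a_0+\int\frac{(-u)^\theta}{(-u)^\theta+r^\theta}d\tau_0(r),\qquad B(u)=a_0+\int\frac{u^\theta}{u^\theta+s^\theta}d\sigma_0(s).
\end{equation}

\begin{lemma}\label{lem:approx}
Every chain is the limit of a bounded sequence of regular pairs. If the chain represents measures with bounded densities, the approximating measures can be chosen with uniformly bounded densities.
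\end{lemma}
\begin{proof}
Let all ranges lie in $(-R,R)$. Keep finitely many indices, and restrict $\sigma^i,\tau^i$ to $[1/T,T]$. The truncated $\tau^i$ accounts for a subinterval of the range of $X^i$, with left endpoint $X^i(0)+\tau^i((0,1/T))$ and length $\tau^i([1/T,T])$. These subintervals leave finitely many gaps in $(-R,R)$. We build $\tau_0$ from left to right, alternating between a piece of the measure $dr/r$ with mass equal to the length of the next gap, and a dilated copy of the next truncated $\tau^i$. We build $\sigma_0$ in the same way, using the same dilation for $\sigma^i$ as for $\tau^i$. Apart from this, all pieces of $\sigma_0$ and $\tau_0$ are placed at a large logarithmic distance from each other. We set $a_0=b_0=-R$, and we have $|\sigma_0|=|\tau_0|=2R$.

As the distances tend to infinity, the gap pieces contribute only constants to the limits in (\ref{conv}), and nothing to $|\Pi|$. We now convolve with $\chi_\theta$ and take a diagonal sequence along which the index set is exhausted, $T$ and the distances tend to infinity, and $\theta\to1$. This gives (\ref{conv}) and $|\Pi^{(n)}|\to1$. It remains to multiply both measures by $|\Pi^{(n)}|^{-1/2}$.

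By (\ref{fixed}), which also holds for each pair of a chain, a bound for $\rho_\mu$ is the same as a bound for the densities of the $\sigma^i$ with respect to $ds/s$. Our construction preserves such a bound up to a constant, and the same is true for $\nu$.
\end{proof}

\section{Matytsin's problem}\label{sec:Mat}

\subsection{The mapping $J$}
For any pair, we have $\Im A<0<\Im B$ in $\HH$. Each $u\in\HH$ therefore solves
\begin{equation}\label{char1}
(1-t)A(u)+tB(u)=x
\end{equation}
for exactly one point $(x,t)=\Psi(u)\in\R\times(0,1)$, namely the one with $t=-\Im A(u)/\Im J(u)$.

\begin{lemma}\label{lem:J}
Equation (\ref{char1}) has at most one solution in $\HH$, and this solution is simple. If it exists, then
\begin{equation}\label{range}
(1-t)X(0)+tY(0)<x<(1-t)X(\infty)+tY(\infty).
\end{equation}
Hence $\Psi$ is a diffeomorphism from $\HH$ onto an open set, and for different pairs of a chain these sets are disjoint.
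\end{lemma}
\begin{proof}
Let $m_t$ be the sum of $(1-t)\tau$ and the reflection of $t\sigma$ in the origin, and let $G(u)=\int(u-v)^{-1}dm_t(v)$. Then (\ref{char1}) reads $uG(u)=c$, with $c=x-(1-t)a_0-tb_0$. For a solution $u\in\HH$, the imaginary part gives $\int v|u-v|^{-2}dm_t=0$. It follows that
\[c=\int\frac{|u|^2}{|u-v|^2}dm_t(v)>0,\qquad |m_t|-c=\int\frac{v^2}{|u-v|^2}dm_t(v)>0,\]
which is (\ref{range}). Now $u$ is a fixed point of $\varphi=c/G:\HH\to\HH$, and $\varphi(iy)\sim icy/|m_t|$ as $y\to\infty$. If $\varphi$ were an automorphism of $\HH$, it would be affine with slope less than $1$, and it would have no fixed point in $\HH$. By the Schwarz lemma, the fixed point is thus unique and satisfies $|\varphi'(u)|<1$. The last claim follows from the implicit function theorem and (\ref{range}).
\end{proof}

\subsection{Solution for regular pairs}
Consider a regular pair which represents $(\mu,\nu)$. Translating $\mu$ by $c$ adds $c\,m(\nu)$ to both sides of (\ref{main}), and similarly for $\nu$. We may therefore assume that $a_0=0$, and we write $L=|\sigma|=|\tau|$.

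By (\ref{regular}), $A$ and $B$ are continuous on $\overline\HH\cup\{\infty\}$. Both are equal to $0$ at $u=0$ and to $L$ at $u=\infty$, and $\Im J>0$ on $\overline\HH\setminus\{0\}$. Consequently $\Psi$ extends continuously to $\overline\HH\setminus\{0\}$, with
\[\Psi(-s)=(X(s),0),\qquad\Psi(r)=(Y(r),1),\]
and $x\to0$ as $u\to0$, $x\to L$ as $u\to\infty$. The set $\Psi(\HH)$ is thus open and relatively closed in $Q=(0,L)\times(0,1)$, so it is equal to $Q$. Moreover, $\Psi$ is a proper continuous bijection, and hence a homeomorphism, from $\overline\HH\setminus\{0\}$ to $(0,L)\times[0,1]$. With $u=\Psi^{-1}(x,t)$, we define
\[f(x,t)=w+i\pi\rho=J(u),\qquad \Phi(x,t)=\int_0^uJ\,dA+\frac t2J(u)^2.\]
The integral converges at $0$ and at $\infty$ by (\ref{regular}). For $x\leq0$ and for $x\geq L$, we extend $f$ by $0$ and $\Phi$ by its constant limits. Both functions are then bounded and continuous on $\R\times[0,1]$. Since $A(u)=x-tf$, we obtain
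\begin{equation}\label{dPhi}
d\Phi=f\,dx-\frac12f^2dt.
\end{equation}
In particular, $\Phi$ is $C^1$ on $\R\times[0,1]$, and $f_t+ff_x=0$ in $Q$.

By Stieltjes inversion and (\ref{fixed}), $\rho(\cdot,0)=\rho_\mu$ and $\rho(\cdot,1)=\rho_\nu$, and these densities are bounded. The imaginary part of (\ref{dPhi}) shows that $(\rho,w)$ satisfies (\ref{weak}). The real part shows that $\phi=\Re\Phi$ satisfies $\phi_x=w$ and $\phi_t=\frac12(\pi^2\rho^2-w^2)$. For any competitor $(\tilde\rho,\tilde w)$, convexity gives
\[\frac12\tilde\rho\tilde w^2+\frac{\pi^2}6\tilde\rho^3\geq\tilde\rho\Big(w\tilde w-\frac{w^2}2\Big)+\frac{\pi^2}2\rho^2\tilde\rho-\frac{\pi^2}3\rho^3=\tilde\rho(\phi_t+\tilde w\phi_x)-\frac{\pi^2}3\rho^3,\]
with equality for $(\rho,w)$. By (\ref{weak}), the integral of the right hand side does not depend on the competitor. Hence $(\rho,w)$ is a minimizer.

\medskip

Next we reduce the minimal action to boundary terms. Let $S_1=\frac12\iint\rho w^2$ and $S_2=\frac{\pi^2}6\iint\rho^3$. We apply (\ref{weak}) to $\phi$, and we integrate the imaginary part of $x\,[(f^2/2)_t+(f^3/3)_x]=0$ over $Q$. This yields
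\[S_1+3S_2=\Big[\int\rho\phi\,dx\Big]_{t=0}^{t=1},\qquad 2(S_1-S_2)=\Big[\int x\rho w\,dx\Big]_{t=0}^{t=1}.\]
Let $W(u)=\int_0^uB\,dA$ and $\widetilde W(u)=\int_0^uA\,dB$. At $t=0$ we have $\Phi=W-x^2/2$ and $w=\Re B-x$. At $t=1$ we have $\Phi=x^2/2-\widetilde W$ and $w=x-\Re A$. We insert $S=\frac12(S_1+3S_2)+\frac12(S_1-S_2)$ in (\ref{Mat}). The second moments cancel, and we find
\begin{equation}\label{UV}
I(\mu,\nu)=\frac U2+\frac{V+\widetilde V}4-\frac{\Sigma(\mu)+\Sigma(\nu)}2-\frac34,
\end{equation}
where, with boundary values taken from $\HH$,
\[U=\E\Re\big[W(-s_1)+\widetilde W(r_1)\big],\quad V=\E\big[X_1\Re B(-s_1)\big],\quad\widetilde V=\E\big[Y_1\Re A(r_1)\big].\]

\subsection{Proof of Theorem \ref{thm:formula}}
We first evaluate (\ref{UV}) for a regular pair. Let
\[\alpha_{ij}=\frac{s_i}{s_i+r_j},\qquad\beta_{ij}=\frac{r_j}{s_i+r_j},\qquad e_{ij}=\alpha_{ij}\beta_{ij},\]
and let $\langle\cdot\rangle$ denote integration against $d\sigma(s_1)d\sigma(s_2)d\tau(r_1)d\tau(r_2)$. We set
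\[T_0=\langle e_{11}\alpha_{12}\beta_{21}\rangle=\E[X_1Y_1],\qquad T_1=\langle e_{11}\alpha_{12}\beta_{22}\rangle,\qquad T_2=\langle e_{11}\alpha_{22}\beta_{21}\rangle.\]
Reducing to a common denominator, one checks that
\[\alpha_{12}\beta_{22}+\alpha_{22}\beta_{21}-\alpha_{12}\beta_{21}=\frac{s_2r_2(s_1+r_1)}{(s_2+r_2)(s_1+r_2)(s_2+r_1)}=e_{22}\kappa,\]
so that
\begin{equation}\label{T}
T_1+T_2=T_0+\E\kappa.
\end{equation}

To compute $U$, we substitute (\ref{pair}) in $W$ and use
\[\int_0^u\frac{z}{z+s}\,d\frac{z}{z-r}=\frac{sr}{(s+r)^2}\log\frac{1+u/s}{1-u/r}+\frac r{s+r}\frac u{u-r}.\]
Together with the analogous formula for $\widetilde W$, this gives, for $u\in\HH$,
\begin{align*}
W(u)&=\int\log\frac{1+u/s}{1-u/r}d\Pi+\int Y(r)\frac{u}{u-r}d\tau(r),\\
\widetilde W(u)&=-\int\log\frac{1+u/s}{1-u/r}d\Pi+\int X(s)\frac{u}{u+s}d\sigma(s).
\end{align*}
The density of $\sigma$ with respect to $ds/s$ is smooth and $O(\min\{s,1/s\}^\theta)$, and the same holds for $\tau$. We can thus let $u\to-s_1$ in the first formula and $u\to r_1$ in the second. By (\ref{kappa}), we obtain
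\begin{equation}\label{U}
U=\E\log|1-\kappa|+T_1+T_2.
\end{equation}

To compute $V$, note that $\Re B(-s_1)$ is the principal value of $\int\frac{s_1}{s_1-s_2}d\sigma(s_2)$. Symmetrizing in $s_1$ and $s_2$, we get
\[V=\frac12\iint\frac{s_1X(s_1)\dot X(s_1)-s_2X(s_2)\dot X(s_2)}{s_1-s_2}d\sigma(s_1)d\sigma(s_2).\]
Here $s_iX(s_i)\dot X(s_i)=\iint r_2\alpha_{i1}\alpha_{i2}^2\,d\tau(r_1)d\tau(r_2)$. Using $\alpha_{1j}-\alpha_{2j}=(s_1-s_2)\beta_{1j}\beta_{2j}/r_j$ and $r_j\alpha_{ij}=s_i\beta_{ij}$, we find
\[\frac{r_2(\alpha_{11}\alpha_{12}^2-\alpha_{21}\alpha_{22}^2)}{s_1-s_2}=e_{12}\alpha_{11}\beta_{21}+e_{12}\alpha_{21}\beta_{22}+e_{22}\alpha_{21}\beta_{12}.\]
After relabeling the variables, the three terms integrate to $T_1$, $T_2$, and $T_0$. Exchanging the roles of $\sigma$ and $\tau$ exchanges $T_1$ and $T_2$, and hence
\begin{equation}\label{V}
V=\widetilde V=\frac12(T_0+T_1+T_2).
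\end{equation}
We substitute (\ref{T})--(\ref{V}) and $\Sigma(\mu)+\Sigma(\nu)=\E\log|(X_1-X_2)(Y_1-Y_2)|$ in (\ref{UV}). This gives (\ref{main}) for regular pairs.

An arbitrary chain is a limit of regular pairs by Lemma \ref{lem:approx}. The left hand side of (\ref{main}) passes to the limit by (\ref{Lip}), and the right hand side by Lemma \ref{lem:cont}. This proves the theorem.

\begin{remark}
If $\sigma$ is a point mass, then so is $\mu$, and (\ref{Theta}) gives $\kappa=\Theta=1$. Formula (\ref{main}) then returns the correct value $m(\mu)m(\nu)$. This confirms the additive constant in (\ref{Mat}).
\end{remark}

\subsection{Proof of Theorem \ref{thm:flow}}
The first statement is contained in Lemma \ref{lem:J}. Take regular approximating pairs with uniformly bounded densities, as in Lemma \ref{lem:approx}, and let $(\rho_n,w_n)$ be their minimizers. The energies $\Sigma$ converge, so by (\ref{Mat}) and (\ref{Lip}), $S(\rho_n,w_n)$ converges to the infimum for $(\mu,\nu)$.

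If (\ref{char}) has a solution, then $(\rho_n,w_n)\to(\rho,w)$ at $(x,t)$ by Hurwitz's theorem. We claim that $\rho_n(x,t)\to0$ otherwise. Suppose that $\rho_n(x,t)\geq\epsilon$ along a subsequence, and let $u_n$ be the corresponding solutions of (\ref{char1}). Then
\[\Im B^{(n)}(u_n)\geq\pi(1-t)\epsilon,\qquad-\Im A^{(n)}(u_n)\geq\pi t\epsilon.\]
For any pair, $\Im B(u)\leq\frac12|\sigma|\sin\arg u$ if $\Re u\geq0$, and $-\Im A(u)\leq\frac12|\tau|\sin\arg u$ if $\Re u\leq0$. So $\arg u_n$ stays away from $0$ and $\pi$. In such a sector, $\Im B(u)=O(\dot Y(|u|))$ and $\Im A(u)=O(\dot X(|u|))$. It follows that, for some fixed $T$, both $\sigma^{(n)}$ and $\tau^{(n)}$ give mass bounded away from $0$ to $[|u_n|/T,|u_n|T]$, and so does $\Pi^{(n)}$ to the square of this interval. Finitely many windows carry all but an arbitrarily small part of $\Pi^{(n)}$. Therefore, for some $i$, the sequence $u_n/c_n^i$ has a limit point in $\HH$, and this point solves (\ref{char}). The claim follows.

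The $\rho_n$ have supports in a fixed compact set and are bounded in $L^3$, and $\rho_nw_n$ is bounded in $L^{3/2}$ by H\"older's inequality. Hence $\rho_n\to\rho$ in $L^1$, and $\rho_nw_n\to\rho w$ in $L^1$ on $\{\rho>0\}$. On $\{\rho=0\}$, we have $\rho_nw_n\to0$ in $L^1$ by the Cauchy-Schwarz inequality. Thus $(\rho,w)$ satisfies (\ref{weak}), and it is a minimizer by Fatou's lemma.

The minimizer is unique almost everywhere on $\{\rho>0\}$, because $S$ is convex in $(\rho,\rho w)$, strictly convex in $\rho$, and strictly convex in $w$ for fixed $\rho$. For a single pair, the above estimates show that $u$ stays in a compact subset of $\HH$ as long as $t(1-t)\rho$ is bounded below, so $\rho$ is continuous on $\R\times(0,1)$. Two pairs $(A,B)$ and $(\widehat A,\widehat B)$ representing $(\mu,\nu)$ therefore have the same set $\{\rho>0\}$ and the same $f$ on it. Since $A=x-tf$ and $B=x+(1-t)f$, the diffeomorphism $\psi=\widehat\Psi^{-1}\circ\Psi$ of $\HH$ satisfies $\widehat A\circ\psi=A$ and $\widehat B\circ\psi=B$. It is then holomorphic outside a discrete set, hence everywhere, and it is a M\"obius transformation. This completes the proof.

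\section{Existence of a representation}\label{sec:exist}

\begin{lemma}\label{lem:Schauder}
Let $R\geq1$, and let $\mu,\nu$ be probability measures on $[-R,R]$ with densities between $\epsilon$ and $1/\epsilon$. Then $(\mu,\nu)$ is represented by a pair with $|\sigma|,|\tau|\leq9R$ and $|a_0|,|b_0|\leq10R$.
\end{lemma}
\begin{proof}
Let
\[n(\Lambda)=\iint_{[1,e^\Lambda]^2}\frac{ds\,dr}{(s+r)^2}=2\log\cosh\frac\Lambda2,\]
and choose $0<\Lambda_0<\Lambda_1$ with $n(\Lambda_0)<\epsilon^2$ and $n(\Lambda_1)>\epsilon^{-2}$. Let $\mathcal K$ be the set of triples $(\Lambda,\mathcal X,\mathcal Y)$, where $\Lambda\in[\Lambda_0,\Lambda_1]$, and where $\mathcal X,\mathcal Y$ map $[0,1]$ onto $[-R,R]$ with difference quotients in $[2Re^{-\Lambda_1},2Re^{\Lambda_1}]$. This is a compact convex subset of $\R\times C[0,1]^2$.

To a triple in $\mathcal K$ we associate the pair with $a_0=b_0=0$ and
\[d\sigma=\rho_\mu\Big(\mathcal X\Big(\frac{\log s}\Lambda\Big)\Big)\frac{ds}s,\qquad d\tau=\rho_\nu\Big(\mathcal Y\Big(\frac{\log r}\Lambda\Big)\Big)\frac{dr}r\qquad\mbox{on $[1,e^\Lambda]$.}\]
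It satisfies $\epsilon^2n(\Lambda)\leq|\Pi|\leq\epsilon^{-2}n(\Lambda)$. We define a new triple as follows. We let $\Lambda^*$ be the point of $[\Lambda_0,\Lambda_1]$ closest to $\Lambda/|\Pi|$, and we let
\[\mathcal X^*(z)=c_1X(e^{\Lambda z})+c_2,\qquad\mathcal Y^*(z)=c_3Y(e^{\Lambda z})+c_4,\]
with constants such that both functions increase from $-R$ to $R$. By the first inequality in (\ref{dot}), the new triple is in $\mathcal K$. Since the functions in $\mathcal K$ are uniformly bi-Lipschitz, $\rho_\mu\circ\mathcal X$ and $\rho_\nu\circ\mathcal Y$ depend continuously on them in $L^1$. Our map is therefore continuous, and it has a fixed point by Schauder's theorem.

At a fixed point, $\Lambda=\Lambda_0$ is impossible because then $|\Pi|<1$, and $\Lambda=\Lambda_1$ is impossible because then $|\Pi|>1$. Hence $|\Pi|=1$. Moreover,
\[1=\int_0^1\rho_\mu(\mathcal X)\,d\mathcal X=c_1\int\dot Xd\sigma=c_1,\]
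and likewise $c_3=1$. With $a_0=c_2$ and $b_0=c_4$, the pair satisfies (\ref{fixed}) and represents $(\mu,\nu)$.

To bound the masses, we write
\[2R=X(e^\Lambda)-X(1)=\int\Big(\frac{e^\Lambda}{e^\Lambda+r}-\frac1{1+r}\Big)d\tau(r).\]
On $[1,e^\Lambda]$, the integrand lies between $\frac12\tanh\frac\Lambda2$ and $\tanh\frac\Lambda4$. The same applies to $\sigma$. If $\Lambda\leq1$, we would have $|\sigma|,|\tau|\geq8$ and $|\Pi|\geq64e/(1+e)^2>1$. So $\Lambda>1$, and $|\sigma|,|\tau|\leq4R/\tanh\frac12\leq9R$. The bounds for $a_0$ and $b_0$ follow from $X(1)=Y(1)=-R$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:exist}}
Let $\mu,\nu$ be supported in $[-R,R]$ with $R\geq1$. They are weak limits of measures as in Lemma \ref{lem:Schauder}, and the corresponding pairs form a bounded sequence. By Lemma \ref{lem:compact}, a subsequence converges to a chain, and this chain represents $(\mu,\nu)$ by Lemma \ref{lem:cont}.

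Suppose that the chain has two indices $i<j$, and let $x_*=X^i(\infty)$ and $y_*=Y^i(\infty)$. Then $\mu((-\infty,x_*))$ and $\nu((-\infty,y_*))$ are both equal to $\sum_{i'\leq i}|\Pi^{i'}|\in(0,1)$. The point $x_*$ lies in none of the ranges of the $X^{i'}$, so the second inequality in (\ref{dot}) gives
\[\int\frac{d\mu(x)}{|x-x_*|}=\sum_{i'}\int\frac{\dot X^{i'}}{|X^{i'}-x_*|}d\sigma^{i'}\leq\sum_{i'}|\sigma^{i'}|.\]
The last sum is the total length of the ranges of the $Y^{i'}$, which is finite. The same argument applies to $\nu$, and (\ref{split}) follows.

\section{Step densities and examples}\label{sec:steps}

\subsection{Proof of Theorem \ref{thm:steps}}
For step densities, (\ref{split}) means that $x_*$ and $y_*$ lie in gaps with the same mass to their left. Under our assumption, $(\mu,\nu)$ is thus represented by a single pair, which satisfies (\ref{fixed}). Since $\sigma$ is finite, we cannot have $X(0)=x_0$ or $X(\infty)=x_p$. Hence $x_k=X(\xi_k)$, and similarly $y_l=Y(\eta_l)$, for increasing positive sequences $\xi_k$ and $\eta_l$. We then have
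\[d\sigma=g\,\frac{ds}s,\quad g=\sum_k\gamma_k1_{(\xi_k,\infty)},\qquad d\tau=h\,\frac{dr}r,\quad h=\sum_l\delta_l1_{(\eta_l,\infty)}.\]
With $a=X(\infty)$ and $b=Y(\infty)$, integration in (\ref{pair}) gives
\begin{equation}\label{ABlog}
A(u)=a+\sum_l\delta_l\log(\eta_l-u),\qquad B(u)=b+\sum_k\gamma_k\log(\xi_k+u),
\end{equation}
and (\ref{Bethe}) follows. Conversely, any ordered solution of (\ref{Bethe}) defines through (\ref{ABlog}) a pair which represents $(\mu,\nu)$. The points $-\xi_k$ and $\eta_l$ are the singularities of $B$ and $A$, labeled by the values of $A$ and $B$ respectively, so their uniqueness follows from Theorem \ref{thm:flow}.

\medskip

It remains to derive (\ref{Li3}) from (\ref{main}). By (\ref{Bethe}), we have $\sum_k\gamma_k(x_ky_l+\log(\xi_k+\eta_l))=-b$. Using this, one checks that both sides of (\ref{Li3}) increase by $c\,m(\nu)$ if $c$ is added to $a$ and to all $x_k$. The same holds with the roles of $\mu$ and $\nu$ exchanged, and so we may assume that $a=b=0$. We write
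\[\lambda_{ij}=\log(s_i+r_j),\quad d_{ij}=\frac1{s_i+r_j},\quad P=d_{11}d_{22},\quad Q=d_{12}d_{21},\]
and $\db{\cdot}$ for integration against $g(s_1)g(s_2)h(r_1)h(r_2)\,ds_1ds_2dr_1dr_2$. Then $\kappa=Q/P$ and $\E H=\db{P^2H}$, and exchanging $r_1$ with $r_2$ exchanges $P$ with $Q$. With $\partial^4=\partial_{s_1}\partial_{s_2}\partial_{r_1}\partial_{r_2}$, integration by parts gives
\begin{equation}\label{parts}
\sum_{k,k',l,l'}\gamma_k\gamma_{k'}\delta_l\delta_{l'}H(\xi_k,\xi_{k'},\eta_l,\eta_{l'})=\db{\partial^4H}.
\end{equation}

We first take $H=G(\ell)$, with $\ell=\log\kappa=\lambda_{11}+\lambda_{22}-\lambda_{12}-\lambda_{21}$. Let $D=(s_1-s_2)(r_1-r_2)=1/Q-1/P$. We have
\begin{align*}
&\ell_{s_ir_i}=-d_{ii}^2,&&\ell_{s_i}\ell_{r_i}=DQd_{ii}^2,\\
&\ell_{s_ir_j}=d_{ij}^2,&&\ell_{s_i}\ell_{r_j}=-DPd_{ij}^2\qquad(i\neq j),
\end{align*}
and all other mixed derivatives of $\ell$ in distinct variables vanish. The chain rule therefore yields
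\[\partial^4G(\ell)=(P-Q)^2G''''-2(P^2-Q^2)G'''+(P^2+Q^2)G''.\]
For $G(\ell)=\Re\Li_3(e^\ell)$, we have $G''=-\log|1-\kappa|$, $G'''=Q/(P-Q)$, and $G''''=PQ/(P-Q)^2$, so that
\[\partial^4\Re\Li_3(\kappa)=-PQ-2Q^2-(P^2+Q^2)\log|1-\kappa|.\]
This identity also holds in the sense of distributions. Indeed, $G(\ell)+\frac12\ell^2\log|\ell|$ is smooth, $\ell/D$ is smooth and non-zero, and $z^2\log|z|$ has a locally integrable second derivative. Since $\db{Q^2\log|1-\kappa|}=\E\log|1-1/\kappa|$, we obtain from (\ref{parts}) that
\begin{equation}\label{id1}
\sum\gamma_k\gamma_{k'}\delta_l\delta_{l'}\Re\Li_3(\kappa)=-\E\kappa-2-2\E\log|1-\kappa|+2\E\lambda_{11}-2\E\lambda_{12}.
\end{equation}

Next we take $H=\lambda_{11}\lambda_{12}\lambda_{21}$, for which
\[\partial^4H=Q^2\lambda_{11}-d_{11}^2Q-d_{11}Q(d_{12}+d_{21}).\]
Since $X(s)=-\int\frac{h(r)}{s+r}dr$, and similarly for $Y$, we have $\db{d_{11}^2Q}=\E[X_1Y_1]$. Relabeling the variables in the last term and using $P(d_{12}+d_{21})=Q(d_{11}+d_{22})$, we get
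\[\db{d_{11}Q(d_{12}+d_{21})}=\db{d_{11}P(d_{12}+d_{21})}=\E[X_1Y_1]+\E\kappa.\]
By (\ref{Bethe}) and (\ref{parts}), it follows that
\begin{equation}\label{id2}
\sum\gamma_k\delta_lx_ky_l\log(\xi_k+\eta_l)=\E\lambda_{12}-2\E[X_1Y_1]-\E\kappa.
\end{equation}
Finally, $\partial_{s_1}\partial_{r_1}\lambda_{11}^2=2d_{11}^2(1-\lambda_{11})$ gives
\begin{equation}\label{id3}
\sum\gamma_k\delta_l\log^2(\xi_k+\eta_l)=2-2\E\lambda_{11}.
\end{equation}
We add (\ref{id1}), (\ref{id2}), and (\ref{id3}) with coefficients $-\frac14$, $-\frac12$, and $-\frac14$. On the right we obtain
\[\E\Big[X_1Y_1+\frac34\kappa+\frac12\log|1-\kappa|\Big]=I(\mu,\nu)+\frac{\Sigma(\mu)+\Sigma(\nu)}2+\frac34,\]
by (\ref{main}). Since $m(\mu)m(\nu)=\frac14\sum\gamma_k\delta_lx_k^2y_l^2$, this is (\ref{Li3}), and the theorem is proved.

\subsection{Examples}

\subsubsection{One equispaced spectrum}
Let $\nu$ be uniform on $[0,c]$, so that $\delta_0=-\delta_1=1/c$. The first equation in (\ref{Bethe}) gives $\kappa(\xi_k,\xi_{k'},\eta_0,\eta_1)=e^{c(x_k-x_{k'})}$. The second and third terms in (\ref{Li3}) cancel, and we obtain
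\[I(\mu,\nu)=\frac12\iint\log\frac{e^{cx}-e^{cx'}}{c(x-x')}d\mu(x)d\mu(x').\]
This agrees with (\ref{HCIZ}), whose numerator is a Vandermonde determinant in this case. If $\mu$ is a point mass instead of a step density, the left hand side of (\ref{char1}) is, in a suitable M\"obius coordinate, the transformation used in \cite{CW}. For general step densities, $e^A$ and $e^B$ in (\ref{ABlog}) are products of powers, like the transformations in \cite{CR}.

\subsubsection{Atomic measures}
Let $\mu$ and $\nu$ have finitely many atoms, and suppose that their distribution functions have no common value in $(0,1)$. By Theorem \ref{thm:exist}, they are represented by a single pair, and $\sigma,\tau$ have as many atoms as $\mu,\nu$ respectively. Thus $A$ and $B$ are rational functions, for any number of atoms and at any coupling. They are determined by algebraic equations, and (\ref{main}) is a finite sum of elementary terms.

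If the distribution functions do have a common value, the chain may split. Let $\mu$ and $\nu$ give mass $\frac12$ to the points $\pm x$ and $\pm y$ respectively, with $x,y>0$, and let $z=xy$. Take $\sigma$ and $\tau$ with two atoms at $e^{\pm c}$, of mass $M$ each for $\sigma$ and $M'$ each for $\tau$, and write $T=\tanh c$. This pair, suitably centered, represents $(\mu,\nu)$ if
\[2x=M'T,\qquad2y=MT,\qquad MM'(2-T^2)=2,\]
and these equations can be solved precisely for $z<\frac12$. One then finds $\E[X_1Y_1]=2z^2$, $\E\kappa=1-2z^2$, and $\E\log\Theta=0$.

For $z\geq\frac12$, we take a chain of two pairs, in each of which $\sigma$ and $\tau$ are point masses at $1$ with $MM'=2$. The ranges are disjoint if $M'\leq2x$ and $M\leq2y$, which can be arranged precisely for $z\geq\frac12$. Within a pair we have $\kappa=1$ and $\Theta=2$, and between the pairs we have $\Theta=1/(4z)$. Formula (\ref{main}) thus gives
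\[I(\mu,\nu)=\begin{cases}\frac12z^2,&z\leq\frac12,\\[2pt] z-\frac14\log(2z)-\frac38,&z\geq\frac12.\end{cases}\]
We recover the known third order transition of Gross-Witten type, which occurs exactly where the pair splits into two.

\end{document}
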